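# Every sparse spin system can be learned from logarithmically many snapshots of one trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ binary spins, each flipping at an unknown positive rate that depends arbitrarily on its neighbours in an unknown bounded-degree graph. We show that the graph and the rates can be recovered in time $O(n^2\log n)$ from $O(\log n)$ snapshots of one trajectory of duration $O(\log n)$. We assume neither reversibility, stationarity, mixing, weak interactions nor a parametric form. In particular, higher-order Markov random fields can be learned in near-quadratic time from their dynamics without observing failed update attempts. This was previously known only for pairwise models. The algorithm alternates screening with local regression. A two-replica entropy inequality shows that each round halves the number of unsolved sites.

## 1. Introduction

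### 1.1 The problem

For $x\in\{\pm1\}^n$, let $x^i$ be $x$ with coordinate $i$ flipped, and put $\nabla_i f(x)=f(x^i)-f(x)$. We write $\|\cdot\|$ for the supremum norm and the induced operator norm. A *spin system* is the continuous-time Markov chain $(X_t)$ with generator
$$Lf=\sum_{k=1}^n c_k\,\nabla_k f .$$

Write $j\to k$ if $j\ne k$ and $\nabla_jc_k\not\equiv0$, and set $N_k=\{k\}\cup\{j:j\to k\}$. Let $G$ be the undirected graph joining $j$ and $k$ when $j\to k$ or $k\to j$. For $n\ge2$, $d\ge1$ and $a,\alpha\in(0,1]$, a **$(d,a,\alpha)$-system** is one in which

- $G$ has maximum degree at most $d$;
- $a\le c_k\le1$ for all $k$;
- $\|\nabla_jc_k\|\ge\alpha$ whenever $j\to k$.

The learner passively observes one trajectory from an arbitrary initial state and must find the sets $N_k$. Trying all possible parent sets takes time $n^{\Theta(d)}$. The question is whether the exponent can be made independent of $d$.

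### 1.2 Best previous results

The main special case is a dynamics reversible for a Markov random field (MRF). From independent samples, the best algorithms for order-$r$ MRFs take time $n^{\Theta(r)}$. This is believed to be necessary, because the problem contains sparse parity with noise [5]. From dynamics, the following was known.

- Bresler, Gamarnik and Shah [2] learn the graph of a pairwise (Ising) model from Glauber dynamics in time $O(n^2\log n)$. They must observe every update attempt, including those that leave the state unchanged.
- Gaitonde, Moitra and Mossel [3] obtain the same running time for MRFs of every order. They also need Glauber dynamics and all update attempts. Learning from the trajectory alone was raised as an open problem in [2] and again in [3].
- The same authors [4] solve that problem for **pairwise** models, under **reversible** dynamics that satisfy a consistency condition. Their class includes Glauber and Metropolis dynamics. They leave the extension to "most reasonable, single-site Markov chains" as a question.

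With arbitrary rates, the model is a binary continuous-time Bayesian network. The general method with a guarantee there is enumeration of parent sets [6].

Recent single-trajectory results for Gaussian models [7, 8] and Hawkes processes [1, 9] concern linear interactions. Recent algorithms for learning quantum Markov generators, such as [10], prepare their own initial states. To my knowledge, no algorithm with a fixed exponent was known for higher-order MRFs observed only through their trajectory, even under Glauber dynamics.

### 1.3 New results

**Theorem 1.** Given $d,a,\alpha$, let $0<\varepsilon\le\alpha/5$ and $0<\beta<1$. There are $h>0$ and an integer $M$ with
$$h^{-1}\le (2d/a)^{O(d)}\varepsilon^{-O(1)},\qquad M\le(2d/a)^{O(d)}\varepsilon^{-O(1)}\log(n/\beta),$$
and a deterministic algorithm with the following properties.

1. It reads $X_t$ at $65M$ prescribed times in $[0,2M]$, any two of which are at least $h$ apart.
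2. For every $(d,a,\alpha)$-system and every initial state, with probability at least $1-\beta$, it outputs every $N_k$ exactly and every $c_k$ to uniform accuracy $\varepsilon$.
3. It uses $O(Mn^2)+C_*Mn\log n$ arithmetic operations, where $C_*=\exp\big((2d/(a\alpha))^{O(d^2)}\big)$.

For fixed parameters, the running time is $O(n^2\log n)$. The algorithm uses neither update attempts nor exact flip times.

**Corollary 2.** Let $\pi\propto e^{\psi}$, where $\psi$ is a multilinear polynomial of any degree. Suppose its dependency graph has maximum degree at most $d$, and each edge lies in a monomial whose coefficient has absolute value at least $\alpha_0\in(0,1/2]$.

Consider any unknown spin system reversible for $\pi$ in which each $c_k$ lies in $[a,1]$ and depends only on $k$ and its neighbours. Then Theorem 1, with $\alpha=2a\alpha_0$, recovers the dependency graph exactly. It also recovers every nonconstant coefficient of $\psi$ to within $\varepsilon/a$.

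If $\|\nabla_k\psi\|\le\lambda$ for all $k$, then Glauber and Metropolis dynamics both qualify, with $a=e^{-\lambda}/2$.

The observation time in Theorem 1 has optimal order in $n$, and an exponential dependence on $d$ is unavoidable.

**Proposition 3.** Let $\alpha\le1-a$ and $n\ge d+2$. Suppose an estimator sees the whole path on $[0,T]$ and recovers the sets $N_k$ with probability at least $1/2$, for every $(d,a,\alpha)$-system and initial state. Then
$$T\ge\alpha^{-2}(1+1/a)^d\left(\tfrac12\log\tbinom{n-1}{d}-\log2\right).$$

The constants in Theorem 1 are large. On the narrower classes that they cover, the algorithms of [3, 4] have much better constants.

### 1.4 Method and credit

The starting point is the estimator of Linkerhägner, Bortolasi, Baldassari, de Hoop and Dokmanić for Hawkes networks [1]. It first screens pairs of nodes with bounded, binned statistics, whose short-time expansions have errors independent of the dimension. It then regresses locally, with guarantees that are uniform over all small candidate sets. We use this design, and Proposition 3 follows their Fano–Girsanov argument.

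In [1], weak coupling ensures that screening keeps every true parent. We have no such guarantee. Instead we prove that, if the edges already found are added to the screening graph, then most remaining sites have all their parents within bounded distance (Proposition 10). So the two stages can be iterated. This inequality is the main new ingredient.

Several other ideas are borrowed:

- Building a square from short flip sequences comes from [4].
- Our two screening quantities are versions of the reciprocal characteristics of a Markov chain [11].
- The test in Section 4 follows Bresler, Mossel and Sly [12].
- Locally consistent Gaussian cuts come from Charikar, Makarychev and Makarychev [13].
- Alternating candidate selection and fitting is the heuristic of Friedman, Nachman and Pe'er [14].

## 2. Preliminaries

Put $s=d+1\ge2$. Each $N_k$ has at most $s$ elements, and each site lies in at most $s$ of the sets $N_k$.

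Let $P_t=e^{tL}$, and let $(\mathcal F_t)$ be the natural filtration. Let $\pi$ be the stationary law of the finite irreducible chain; it appears only in the analysis. We write $\chi_S(x)=\prod_{i\in S}x_i$ and $f=\sum_S\hat f(S)\chi_S$. Thus $|\hat f(S)|\le\|f\|$ and $\nabla_i\chi_S=-2\cdot\mathbf 1\{i\in S\}\chi_S$. The letter $C$ denotes absolute constants.

If $f$ depends on at most $m$ coordinates, then at most $m$ terms of $Lf$ are nonzero. Hence
$$Lf\text{ depends on at most }sm\text{ coordinates},\qquad \|Lf\|\le2m\|f\|. \tag{1}$$

Fix the parameters
$$p=\frac13\Big(\frac{a}{9s^6}\Big)^{2s},\qquad \Lambda=\frac{18s2^s}{a^2\alpha^2p^2},\qquad \delta=\frac1{4s\Lambda},\qquad R=\lceil\delta^{-2s}\rceil,$$
$$\eta=\frac{a^6p\delta^2}{46s^2},\qquad \gamma=a^2p\eta^2,\qquad h=\frac{\gamma\varepsilon}{C_0s^{C_0}},\qquad M=\lceil C_1h^{-18}\log(n/\beta)\rceil .$$
Here $C_0\ge64$ and $C_1$ are sufficiently large absolute constants. Note that $\gamma\le\eta\le\delta<a\alpha$.

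The algorithm reads the state at the times
$$2b+1+rh,\qquad 0\le b<M,\quad 0\le r\le64 .$$

The following lemma replaces any mixing assumption.

**Lemma 4.** If $f$ depends on at most $s^2$ coordinates and has degree at most $2s$, then $P_1(f^2)\ge p\|f\|^2$ everywhere. In particular, each pattern on at most $2s$ sites has probability at least $p$ at time $1$, from any initial state, and also under $\pi$.

*Proof.* Put $m=s^2$ and $r=2s$. Let $Q$ be the set of coordinates on which $f$ depends. Fix $x$, and let $x^A$ be $x$ with the coordinates in $A\subseteq Q$ flipped.

As a function of the indicator vector of $A$, the value $f(x^A)$ is a multilinear polynomial of degree at most $r$. The coefficient of the monomial indexed by $A$ is $\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}f(x^{A'})$. Therefore
$$\|f\|\le\sum_{l\le r}\binom ml2^l\max_{|A|\le r}|f(x^A)|\le(3m)^r\max_{|A|\le r}|f(x^A)| .$$
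Let $A$ attain the maximum.

Construct the chain from independent rate-one Poisson clocks with uniform marks in $[0,1]$. When the clock at $k$ rings, that site flips if the mark is at most the current value of $c_k$. Consider the event that, during $[0,1/m]$, each clock in $A$ rings exactly once, with mark at most $a$, and no other clock in $Q$ rings. This event has probability at least $e^{-1}(a/m)^r$, and it forces $f(X_{1/m})=f(x^A)$.

So $P_{1/m}(f^2)\ge p\|f\|^2$ everywhere. Applying $P_{1-1/m}$ proves the first claim. For the second, take $f$ to be the indicator of the pattern, and use $2s\le s^2$ and $\pi P_1=\pi$. ∎

## 3. Screening

Identify functions with multiplication operators. Define
$$\tau_if(x)=f(x^i),\qquad F_i=c_i\tau_i,\qquad Z_if(x)=x_if(x),\qquad V=\sum_kc_k .$$
Then $\|F_i\|\le1$ and $L=\sum_kF_k-V$. Conjugation by $Z_i$ negates $F_i$ and fixes every other term of $L$, so
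$$F_i=\tfrac12(L-Z_iLZ_i). \tag{2}$$

For $i\neq j$, let $w_{ij}(x)=c_i(x)c_j(x^i)\in[a^2,1]$. We screen for the two functions
$$\kappa_{ij}=w_{ij}-w_{ji}=c_i\nabla_ic_j-c_j\nabla_jc_i,\qquad v_{ij}=\nabla_i\nabla_jV . \tag{3}$$
Note that $F_iF_j=w_{ij}\tau_i\tau_j$ and $[F_i,F_j]=\kappa_{ij}\tau_i\tau_j$.

The first function alone is not enough: it vanishes for all pairs under the Glauber dynamics of a single parity. Both can vanish on a true edge. For example, take $n=3$ and
$$c_1=c_2=(2-x_1x_2)/8,\qquad c_3=(2+x_1x_2)/4 .$$
Then $1\to2$ and $2\to1$, but $\kappa_{12}=v_{12}=0$.

To avoid cancellation over time, we measure squares. Put $D_{ij}=[[L,F_i],F_j]$ and
$$W^1_{ij}=[F_i,F_j]\,F_iF_j\,[F_i,F_j],\qquad W^2_{ij}=D_{ij}\,F_iF_j\,D_{ij}.$$
Let $\mathbf 1$ denote the constant function.

**Lemma 5.**

(a) $W^1_{ij}\mathbf 1\ge a^2\kappa_{ij}^2$.

(b) Let $0\le\zeta\le1$. Suppose $\|\kappa_{ij}\|\le\zeta$, and $\min(\|\kappa_{ki}\|,\|\kappa_{kj}\|)\le\zeta$ for every $k\notin\{i,j\}$. Then $W^2_{ij}\mathbf 1\ge a^6v_{ij}^2-45s^2\zeta$.

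(c) If $\operatorname{dist}_G(i,j)\ge3$, then $W^1_{ij}=W^2_{ij}=0$.

*Proof.* For any function $g$,
$$(g\tau_i\tau_j)F_iF_j(g\tau_i\tau_j)\mathbf 1=g^2\cdot(\tau_i\tau_jw_{ij})\ge a^2g^2. \tag{4}$$
Taking $g=\kappa_{ij}$ proves (a).

For (b), start from $[L,F_i]=\sum_k[F_k,F_i]+(\nabla_iV)F_i$. Taking the commutator with $F_j$ gives
$$D_{ij}=-v_{ij}F_iF_j+\mathcal E,\qquad \mathcal E=(\tau_j\nabla_iV)\cdot[F_i,F_j]+\sum_k[[F_k,F_i],F_j].$$
Only the at most $d$ neighbours of $i$ in $G$ contribute to the last sum. If $k=j$ or $\|\kappa_{ki}\|\le\zeta$, the $k$th term has norm at most $2\zeta$. Otherwise $\|\kappa_{kj}\|\le\zeta$, and the Jacobi identity
$$[[F_k,F_i],F_j]=[[F_k,F_j],F_i]+[F_k,[F_i,F_j]]$$
bounds its norm by $4\zeta$.

Since $\|\nabla_iV\|\le s$, we get $\|\mathcal E\|\le5s\zeta$ and $\|v_{ij}\|\le2s$. Deleting $\mathcal E$ from both copies of $D_{ij}$ therefore changes $W^2_{ij}$ in norm by at most
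$$2(2s)(5s\zeta)+(5s\zeta)^2\le45s^2\zeta .$$
Now (4), with $g=-v_{ij}w_{ij}$, proves (b).

In case (c), we have $\kappa_{ij}=v_{ij}=0$. The hypothesis of (b) also holds with $\zeta=0$, so $\mathcal E=0$. ∎

Although $W^2_{ij}$ involves the whole generator, it can be estimated from the spins at $i$ and $j$ alone.

**Lemma 6.** For $W\in\{W^1_{ij},W^2_{ij}\}$ there is a function $Y$ of the spins at $i,j$ at times $0,h,\dots,64h$ such that, for every $x$,
$$|Y|\le Ch^{-8},\qquad |\mathbb E_xY-(W\mathbf 1)(x)|\le Cs^Ch .$$
It does not depend on the rates and is computable in $O(1)$ operations.

*Proof.* By (2), $W$ is a fixed linear combination of words $g_0Lg_1\cdots Lg_m$ with $m\le8$ and $g_r\in\{1,x_i,x_j,x_ix_j\}$. It suffices to treat one word.

Choose constants $b_0,\dots,b_8$ with $\sum_rb_rr^u=\mathbf 1\{u=1\}$ for $0\le u\le8$; this is a Vandermonde system. Put
$$L_h=h^{-1}\sum_{r=0}^8b_rP_{rh}.$$
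Since $\|P_t\|\le1$, Taylor's formula gives
$$\|L_h\|\le C/h,\qquad \|(L_h-L)f\|\le Ch^8\|L^9f\| . \tag{5}$$

By the Markov property, $(g_0L_hg_1\cdots L_hg_m\mathbf 1)(x)=\mathbb E_xY$, where
$$Y=h^{-m}\sum_{r_1,\dots,r_m=0}^8b_{r_1}\cdots b_{r_m}\prod_{l=0}^mg_l\big(X_{(r_1+\dots+r_l)h}\big).$$
This satisfies $|Y|\le Ch^{-8}$. The bias telescopes as
$$\sum_{r=1}^m g_0L_h\cdots L_hg_{r-1}(L_h-L)f_r,\qquad f_r=g_rL\cdots Lg_m\mathbf 1 .$$
Each summand has at most seven factors $L_h$ to the left of $L_h-L$. Applying (1) at most sixteen times gives $\|L^9f_r\|\le Cs^C$. By (5), each summand is therefore at most $Ch^{-7}h^8s^C$ in norm. ∎

For $i<j$ and $\nu\in\{1,2\}$, evaluate the statistic for $W^\nu_{ij}$ starting at each time $2b+1$, and average the $M$ values. Let $H$ be the graph containing $ij$ when either average is at least $\gamma/2$.

**Lemma 7.** With probability at least $1-\beta/2$, the following all hold:

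- **(H1)** $H$ has maximum degree at most $d^2$.
- **(H2)** If $\|\kappa_{ij}\|>\eta$, then $ij\in H$.
- **(H3)** If $\|v_{ij}\|>\delta$, then $\operatorname{dist}_H(i,j)\le2$.

*Proof.* The $b$th value of a statistic is $\mathcal F_{2b+2}$-measurable. By Lemma 6 and the choice of $h$, its conditional mean given $\mathcal F_{2b}$ is within $\gamma/4$ of $P_1(W^\nu_{ij}\mathbf 1)(X_{2b})$.

Apply Azuma's inequality and a union bound. Except with probability $2n^2\exp(-M\gamma^2h^{16}/C)\le\beta/2$, every average differs by less than $\gamma/2$ from
$$\frac1M\sum_{b<M}P_1(W^\nu_{ij}\mathbf 1)(X_{2b}). \tag{6}$$
Work on this event.

By Lemma 5(c), edges of $H$ join sites at $G$-distance at most $2$. This gives (H1).

The function $\kappa_{ij}$ depends on at most $2s$ coordinates. If $\|\kappa_{ij}\|>\eta$, then Lemmas 4 and 5(a) show that (6), with $\nu=1$, is at least $a^2p\eta^2=\gamma$. This gives (H2).

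Finally, suppose $\|v_{ij}\|>\delta$ and $\operatorname{dist}_H(i,j)>2$. By (H2), Lemma 5(b) applies with $\zeta=\eta$. The function $v_{ij}=\sum_{k:\,i\in N_k}\nabla_i\nabla_jc_k$ has degree at most $s$ and depends on at most $s^2$ coordinates. By Lemma 4, the quantity (6) with $\nu=2$ is at least
$$a^6p\delta^2-45s^2\eta=s^2\eta\ge\gamma .$$
So $ij\in H$, a contradiction. ∎

## 4. Local regression

Fix a site $k$, and let
$$\xi_b=h^{-1}\mathbf 1\{(X_{2b+1+h})_k\ne(X_{2b+1})_k\}.$$
For $S\ni k$ and $u\in\{\pm1\}^S$, let $\tilde c_k(S,u)$ be the average of $\xi_b$ over those $b$ with $X_{2b+1}|_S=u$. Set it to zero if there are none. This is the least-squares fit of $\xi_b$ by a function of the spins in $S$.

**Lemma 8.** With probability at least $1-\beta/2$,
$$|\tilde c_k(S,u)-c_k(u)|\le\varepsilon$$
simultaneously for all $k$, all $S\supseteq N_k$ with $|S|\le2s$, and all $u\in\{\pm1\}^S$.

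*Proof.* Given $x$, let $g(y)=\mathbf 1\{y_k\ne x_k\}$. Then $g(x)=0$, $Lg(x)=c_k(x)$ and $\|Lg\|\le1$. By (1), $\|L^2g\|\le2s$. Taylor's formula gives
$$\big|\mathbb E[\xi_b\mid\mathcal F_{2b+1}]-c_k(X_{2b+1})\big|\le sh\le\varepsilon/2 .$$

Let $I_b=\mathbf 1\{X_{2b+1}|_S=u\}$. Lemma 4 gives $\mathbb E[I_b\mid\mathcal F_{2b}]\ge p$. By two applications of Azuma's inequality,
$$\sum_bI_b\ge\frac{pM}2,\qquad \Big|\sum_bI_b\big(\xi_b-\mathbb E[\xi_b\mid\mathcal F_{2b+1}]\big)\Big|\le\frac{pM\varepsilon}4,$$
except with probability $3\exp(-M(hp\varepsilon)^2/C)$. These inequalities give the claimed accuracy. A union bound over the at most $n(2n+1)^{2s}$ triples $(k,S,u)$ finishes the proof. ∎

For a candidate set $\Gamma\ni k$, define $\operatorname{Fit}(k,\Gamma)$ as follows. Call $S$ *admissible* if $k\in S\subseteq\Gamma$ and $|S|\le s$. An admissible $S$ *passes* if
$$|\tilde c_k(S\cup S',u)-\tilde c_k(S\cup S',u')|\le\alpha/2$$
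for every admissible $S'$ and all $u,u'\in\{\pm1\}^{S\cup S'}$ that agree on $S$. Return a smallest passing set, or $\{k\}$ if none passes.

On the event of Lemma 8,
$$N_k\subseteq\Gamma\quad\Longrightarrow\quad\operatorname{Fit}(k,\Gamma)=N_k . \tag{7}$$
Indeed, $N_k$ passes because $2\varepsilon\le\alpha/2$. If $S$ omits some $j\in N_k$, take $S'=N_k$. Two patterns differing only at $j$ then give a difference of at least $\alpha-2\varepsilon>\alpha/2$, so $S$ fails.

Statement (7) holds for all $\Gamma$ at once, so $\Gamma$ may depend on the data.

## 5. Most missing neighbourhoods are nearby

This section does not involve the data. We use one published result.

**Theorem (Deza and Maehara [15]).** If $(Q,\rho)$ is a metric space with $m$ points and $0<c\le0.72/m$, then $(Q,\rho^c)$ embeds isometrically in a Euclidean space.

We would like a random two-colouring of a graph that rarely separates adjacent vertices but often separates distant ones. We only need it on small sets, provided the laws are consistent.

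**Lemma 9.** Let $K$ be a graph on $[n]$, and put $\theta=R^{-1/(2s)}$. There are probability laws $\mu_S$ on colourings $\sigma\in\{\pm\}^S$, for $1\le|S|\le s$, such that:

1. If $S'\subseteq S$, the marginal of $\mu_S$ on $S'$ is $\mu_{S'}$.
2. If $K[S]$ is connected, then $\mu_S(\sigma\text{ is not constant})\le s\theta$.
3. If $i,j\in S$ and $\operatorname{dist}_K(i,j)\ge R$, then $\mu_S(\sigma_i\ne\sigma_j)\ge1/3$.

*Proof.* The function $\rho=\min(\operatorname{dist}_K/R,1)$ is a metric. By the Deza–Maehara theorem, $\rho^{1/(2s)}$ is a Euclidean distance on each $S$. The Gaussian kernel $e^{-|y-y'|^2}$ is positive semidefinite, so
$$\big(\exp(-\rho(i,j)^{1/s})\big)_{i,j\in S}$$
is a covariance matrix. Let $\mu_S$ be the law of the signs of a centred Gaussian vector with this covariance. The entries do not depend on $S$, which proves 1.

Two standard Gaussians with correlation $\cos(\pi t)$, where $0\le t\le1$, have different signs with probability $t$. (In this paragraph $\pi$ is the number.) If $\operatorname{dist}_K(i,j)\ge R$, the correlation is $e^{-1}<1/2$, so $t>1/3$. This proves 3. If $ij\in K$, then
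$$2t^2\le1-\cos(\pi t)=1-e^{-\theta^2}\le\theta^2,$$
so $t\le\theta$. A union bound over a spanning tree of $K[S]$ proves 2. ∎

**Proposition 10.** Let $K$ be any graph on $[n]$ such that
$$\|\kappa_{ij}\|\le\delta\quad\text{and}\quad\|v_{ij}\|\le\delta\qquad\text{for all distinct }i,j\text{ with }ij\notin K. \tag{8}$$
Define
$$B=\{k:N_k\text{ is not a clique of }K\},$$
$$B_R=\{k:\operatorname{dist}_K(k,j)\ge R\text{ for some }j\in N_k\}.$$
Then $|B_R|\le|B|/(2s)$.

The bound is proportional to $|B|$, not to $n$. This is what allows the iteration to reach exact recovery.

*Proof.* Put $\ell_k=\log c_k$. Both $\hat c_k(S)$ and $\hat\ell_k(S)$ vanish unless $S\subseteq N_k$. Also $|\hat c_k(S)|\le1$ and $|\hat\ell_k(S)|\le\log(1/a)$.

**Step 1: consequences of (8).** Let $i\ne j$ be nonadjacent in $K$. The logarithm is $a^{-2}$-Lipschitz on $[a^2,1]$, so
$$\|\nabla_i\ell_j-\nabla_j\ell_i\|=\|\log w_{ij}-\log w_{ji}\|\le\delta/a^2 .$$
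Taking Fourier coefficients of this function and of $v_{ij}$ gives
$$|\hat\ell_j(S)|\le\frac{\delta}{2a^2}\qquad\text{if }i\in S,\ j\notin S, \tag{9}$$
$$|\hat\ell_i(S)-\hat\ell_j(S)|\le\frac{\delta}{2a^2}\quad\text{and}\quad|\hat V(S)|\le\frac\delta4\qquad\text{if }i,j\in S. \tag{10}$$

**Step 2: two replicas.** Let $x,y$ be independent samples from the stationary law $\pi$. Given a colouring $\sigma$ of a set containing $k$, define a configuration $z=z^{k,\sigma}$ on that set by
$$z_j=x_j\ \text{ if }\sigma_j=\sigma_k,\qquad z_j=y_j\ \text{ otherwise}.$$
For a colouring $\sigma$ of $N_k$, put
$$q_k(\sigma)=\mathbb E\Big[c_k(x)\log\frac{c_k(x)}{c_k(z)}-c_k(x)+c_k(z)\Big].$$
Let $\bar q_k$ be its mean under $\mu_{N_k}$.

For $u,u'\in(0,1]$ we have $u\log(u/u')-u+u'\ge(u-u')^2/2$. In particular, $q_k\ge0$.

Suppose $k\in B_R$, and choose $j\in N_k$ with $\operatorname{dist}_K(k,j)\ge R$. Choose a pattern $\omega$ on $N_k$ with $|c_k(\omega)-c_k(\omega^j)|\ge\alpha$. By Lemma 4, the event that $x=\omega$ and $y=\omega^j$ on $N_k$ has probability at least $p^2$. If also $\sigma_j\ne\sigma_k$, then $z=\omega^j$. By Lemma 9(3), $\bar q_k\ge\alpha^2p^2/6$.

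Since $R\ge2$, we have $B_R\subseteq B$. Therefore
$$\frac{\alpha^2p^2}{6}|B_R|\le\sum_{k\in B}\bar q_k . \tag{11}$$

**Step 3: expansion and a stationarity identity.** For nonempty $S$ and a colouring of $S\cup\{k\}$, write $S^\pm=\{j\in S:\sigma_j=\pm\}$. Define
$$A_{k,S}(\sigma)=\mathbb E\big[c_k(x)(\chi_S(x)-\chi_S(z^{k,\sigma}))\big],$$
$$\Delta_S(\sigma)=\pi(\chi_{S^+})\,\pi(\chi_{S^-})-\pi(\chi_S).$$
Both have absolute value at most $2$. The first vanishes when $\sigma$ is constant on $S\cup\{k\}$. The second equals $\mathbb E[\chi_S(z^{k,\sigma})-\chi_S(x)]$, does not depend on $k$, and vanishes when $\sigma$ is constant on $S$.

Let $\bar A_{k,S}$ and $\bar\Delta_S$ be the means under $\mu_{S\cup\{k\}}$ and $\mu_S$. Expand $\ell_k$ and $c_k$ in Fourier series, and use the consistency in Lemma 9(1). This gives
$$\sum_{k\in B}\bar q_k=\sum_{k\in B}\ \sum_{\emptyset\ne S\subseteq N_k}\Big(\hat\ell_k(S)\bar A_{k,S}+\hat c_k(S)\bar\Delta_S\Big). \tag{12}$$

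For every set $Q$, stationarity gives
$$\sum_{k\in Q}\pi(c_k\chi_Q)=-\tfrac12\pi(L\chi_Q)=0 .$$
Apply this with $Q=S$, $S^+$ and $S^-$. For every colouring of $S$,
$$\sum_{k\in S}A_{k,S}=\sum_{k\in S}\pi(c_k\chi_S)-\pi(\chi_{S^-})\sum_{k\in S^+}\pi(c_k\chi_{S^+})-\pi(\chi_{S^+})\sum_{k\in S^-}\pi(c_k\chi_{S^-})=0. \tag{13}$$

**Step 4: bounding (12).** At most $2^s|B|$ pairs $(k,S)$ occur in (12), and hence at most $2^s|B|$ sets $S$. We use the following observation twice:

$(\ast)$ If $S$ is not a clique of $K$, then every $k$ with $S\subseteq N_k$ belongs to $B$.

The terms $\hat c_k(S)\bar\Delta_S$ fall into two cases.

- *$S$ is a clique.* By Lemma 9(2), each pair contributes at most $2s\theta$.
- *$S$ is not a clique.* By $(\ast)$, the coefficients of $\bar\Delta_S$ in (12) add up to $\hat V(S)$. By (10), each such set contributes at most $\delta/2$ in total.

The terms $\hat\ell_k(S)\bar A_{k,S}$ fall into three cases.

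- *$K[S\cup\{k\}]$ is connected.* By Lemma 9(2), each pair contributes at most $2s\theta\log(1/a)$.
- *$K[S\cup\{k\}]$ is disconnected and $k\notin S$.* Some $i\in S$ is nonadjacent to $k$. By (9), each pair contributes at most $\delta/a^2$.
- *$K[S]$ is disconnected and $k\in S$.* Fix $S$ and some $k_0\in S$. By $(\ast)$ and then (13), these terms add up to
$$\sum_{k\in S}\hat\ell_k(S)\bar A_{k,S}=\sum_{k\in S}\big(\hat\ell_k(S)-\hat\ell_{k_0}(S)\big)\bar A_{k,S}.$$
Two distinct vertices of a disconnected graph are nonadjacent or have a common non-neighbour. So (10) bounds each difference by $\delta/a^2$, and the set contributes at most $2s\delta/a^2$.

Add the five bounds. Since $1+\log(1/a)\le1/a$ and $s\ge2$,
$$\sum_{k\in B}\bar q_k\le2^s|B|\cdot\frac{3s}{a^2}(\theta+\delta).$$
Together with (11), this gives $|B_R|\le\Lambda(\theta+\delta)|B|$. Finally, $\theta\le\delta=1/(4s\Lambda)$. ∎

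## 6. Proof of Theorem 1

**The algorithm.**

1. Compute the screening graph $H$. Abort if it violates (H1). Set $S^0_k=\{k\}$ for every $k$.
2. For $t=0,1,\dots,\lfloor\log_2n\rfloor$:
   - Form $J_t$ by adding to $H$ every pair $j\ne k$ with both $j\in S_k^t$ and $k\in S_j^t$.
   - For every $k$, let $\Gamma$ be the ball of radius $2R$ about $k$ in $J_t$, and set $S_k^{t+1}=\operatorname{Fit}(k,\Gamma)$.
3. Output the final sets $S_k$ and the tables $\tilde c_k(S_k,\cdot)$, clipped to $[a,1]$.

**Correctness.** Work on the events of Lemmas 7 and 8, which together have probability at least $1-\beta$. Let $U_t=\{k:S_k^t\ne N_k\}$. We claim that
$$|U_{t+1}|\le|U_t|/2 .$$

Let $K$ join all distinct sites at distance at most $2$ in $J_t$. Since $H\subseteq J_t$ and $\eta\le\delta$, properties (H2) and (H3) imply (8). Let $B$ and $B_R$ be as in Proposition 10.

Suppose $N_k\cap U_t=\emptyset$, and let $j\to k$. There are two cases.

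- If also $k\to j$, then $j\in S_k^t$ and $k\in S^t_j$. So $jk\in J_t$.
- Otherwise (3) gives $\kappa_{jk}=c_j\nabla_jc_k$. Then $\|\kappa_{jk}\|\ge a\alpha>\eta$, so $jk\in H$ by (H2).

Thus $k$ is adjacent in $J_t$ to every other member of $N_k$, and $N_k$ is a clique of $K$. Consequently every $k\in B$ has $N_k\cap U_t\ne\emptyset$. Each site lies in at most $s$ neighbourhoods, so $|B|\le s|U_t|$.

If $k\notin B_R$, then $N_k$ lies in the ball of radius $2R$ about $k$ in $J_t$. By (7), $k\notin U_{t+1}$. Proposition 10 now gives
$$|U_{t+1}|\le|B_R|\le\frac{|B|}{2s}\le\frac{|U_t|}2 .$$

After $\lfloor\log_2n\rfloor+1$ rounds, no unsolved site remains. Lemma 8 gives the accuracy of the tables.

**Cost.** The bounds on $h$ and $M$ follow from Section 2, using $\varepsilon\le\alpha$. Screening takes $O(Mn^2)$ operations.

Each $S_k^t$ contains $k$ and has size at most $s$, whether or not it is correct. We add only mutually selected pairs, so $J_t$ has maximum degree at most $d^2+d\le s^2$. Each candidate ball therefore has at most $s^{4R+2}$ sites, and each call to Fit takes $s^{O(sR)}M$ operations. There are $O(n\log n)$ calls, and $R\le(2d/(a\alpha))^{O(d^2)}$. This gives the stated running time. ∎

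## 7. The remaining proofs

**Proof of Corollary 2.** Detailed balance says that $\nabla_k\ell_k=-\nabla_k\psi$, where $\ell_k=\log c_k$. Hence
$$\hat\psi(S)=-\hat\ell_k(S)\qquad\text{whenever }k\in S. \tag{14}$$

If $jk$ is an edge of the dependency graph, then some $S\ni j,k$ has $|\hat\psi(S)|\ge\alpha_0$. By (14), $\|\nabla_j\ell_k\|\ge2\alpha_0$. The logarithm is $a^{-1}$-Lipschitz on $[a,1]$, so $\|\nabla_jc_k\|\ge2a\alpha_0$. If $jk$ is not an edge, then $\nabla_jc_k=0$ by assumption.

So the chain is a $(d,a,2a\alpha_0)$-system, and $G$ is the dependency graph. The output tables determine each $\ell_k$ to uniform accuracy $\varepsilon/a$. By (14), they determine each nonconstant coefficient of $\psi$ to the same accuracy. ∎

**Proof of Proposition 3.** Let sites $1,\dots,n-1$ evolve independently, flipping from $-1$ to $+1$ at rate $a$ and back at rate $1$. Start them in their stationary law, and start site $n$ at $+1$. For each $d$-element set $S\subseteq[n-1]$, let
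$$c_n(x)=1-\alpha\,\mathbf 1\{x_j=1\text{ for all }j\in S\}.$$
This is a $(d,a,\alpha)$-system. Let $\mathbb P_S$ be its path law on $[0,T]$, and let $\mathbb P_0$ be the law with $c_n\equiv1$.

Girsanov's formula for jump processes gives
$$\mathrm{KL}(\mathbb P_S\|\mathbb P_0)=\mathbb E_S\int_0^T(c_n\log c_n-c_n+1)(X_t)\,dt\le T\alpha^2\Big(\frac a{1+a}\Big)^d,$$
where we used $u\log u-u+1\le(u-1)^2$.

For uniformly random $S$, the mutual information between $S$ and the path is at most the average of these divergences. By Fano's inequality, success probability $1/2$ requires that information to be at least $\frac12\log\binom{n-1}d-\log2$. ∎
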